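# A closed formula for the evaluation of foams of simply-laced type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simply-laced root system we give a combinatorial formula which evaluates closed foams labeled by minuscule representations to integral polynomials. It extends to a trivalent TQFT whose state spaces are free and categorify the quantum evaluation of planar webs. In type A the formula is, up to a global sign, that of Robert and Wagner. In type D the state spaces categorify the web evaluation of Bodish, Robert and Wagner. Types $E_6$ and $E_7$ are covered as well.

## 1. Introduction

### 1.1. Background

Murakami, Ohtsuki and Yamada [MOY] expressed the quantum $\mathfrak{sl}_N$ evaluation of planar webs as a positive state sum. Robert and Wagner [RW] lifted it to a state sum for closed foams. They proved that the associated state spaces are free and have the MOY polynomials as graded ranks. They also asked for a version for other Lie algebras, and suggested that their bichrome surfaces should become surfaces indexed by positive roots.

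Their formula has since been used to prove functoriality of link homology [ETW]. It has been deformed [KK], and adapted to the annulus [Ak] and to unoriented $SL(3)$ foams [KR]. All of this stays in type A. Even there, the passage from $\mathfrak{gl}_N$ to $\mathfrak{sl}_N$ for $N\ge4$ is described as unclear in [GKWZ].

Outside type A, the closest work is that of Bodish, Robert and Wagner [BRW]. They found a positive state sum for webs of type D and raised the hope of categorifying it. Bodish, Elias and Rose [BER] conjecture that foams exist in every simply-laced type, and note that they remain to be defined for $\mathfrak{so}_8$. We know of no earlier foam evaluation in type D or E.

### 1.2. Summary of the results

#### 1.2.1. Main result

Let $\Phi$ be an irreducible simply-laced root system, with roots of squared length 2. Denote by $Q\subset P$ the root and weight lattices, by $W$ the Weyl group and by $\mathfrak g$ the Lie algebra. Put $R=\mathrm{Sym}_{\mathbb Z}Q$, with roots in degree 2.

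A coloring $h$ of a foam $F\subset\mathbb R^3$ assigns a weight to each complementary region, so that the jump across each facet is minuscule. For a root $\beta$, the facets across which $(\beta,h)$ jumps form a surface, whose components we call *walls*. For such a wall $Z$, let $\beta_Z$ be the root among $\pm\beta$ whose pairing with $h$ increases from the side where it is even to the side where it is odd. We set
$$\langle F\rangle=\sum_h\,(-1)^{\sum_x k(x)\lfloor |h(x)|^2/2\rfloor}\;\frac{D(h)}{\prod_{Z}\beta_Z^{\chi(Z)/2}} .$$
Here $x$ runs over the regions, $D(h)$ is the contribution of the decorations, and the integers $k(x)$ are explicit and independent of $h$. In types D and E,
$$k(x)=\sum_{f\text{ facet adjacent to }x}\Big(m_f\,\chi(f)-\tfrac12\#\{\text{singular points on } f\}\Big).$$
The constant $m_f$ is $n-2$ for a vector facet of $D_n$, $2$ for a half-spin facet, $3$ in type $E_6$ and $4$ in type $E_7$.

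**Theorem.**
1. *For every closed decorated foam, $\langle F\rangle$ lies in $R$. It is $W$-invariant if the decorations are equivariant.*
2. *This evaluation extends to a monoidal functor $M$ from webs and foams to free graded $R$-modules.*
3. *The graded rank of $M(\Gamma)$ is the quantum evaluation $\langle\Gamma\rangle_q$ of the web $\Gamma$.*

The proof in [RW] categorifies relations which suffice to reduce every web. We use no such relations beyond $\mathfrak{sl}_3$. The module $M(\Gamma)$ is defined by one condition for each root, in the style of Goresky–Kottwitz–MacPherson [GKM]. A depth argument reduces its freeness to subsystems of rank two.

Several ingredients are borrowed. Kempe moves, and their use to cancel poles, come from [RW]. Colorings of regions are the torus-fixed points of the configuration spaces of [FKK]. A reduction to rank two for triangular bases appears for GKM graphs in [GZ]. The foams of Proposition 3.4 are Khovanov's [Kh].

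#### 1.2.2. Applications and scope

In type A we recover the formula of [RW] for embedded foams, up to a sign depending only on the foam. Circles yield the equivariant cohomology of the minuscule flag varieties, including the Cayley plane and the Freudenthal variety. In type $E_6$ we show that the universal construction used in [RW] gives a module of too small a rank, which is why $M$ is defined differently.

Only minuscule labels are treated, so there is nothing to say in type $E_8$. We do not give a presentation by local relations.

### 1.3. Outline of the paper

Section 2 defines the evaluation and proves that it is a polynomial. Section 3 constructs $M$ and proves the theorem. Section 4 contains the applications. Appendix A collects three computations in types D and E.

## 2. Evaluation of foams

### 2.1. Foams, colorings and walls

A nonzero weight $\mu$ is *minuscule* if $|(\beta,\mu)|\le1$ for all roots $\beta$. Each nonzero class of $P/Q$ contains exactly one $W$-orbit of minuscule weights. We use the usual coordinates $\varepsilon_i$ in types A and D. The symbol $\equiv$ denotes congruence modulo 2 unless another modulus is given.

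**Definition 2.1.** A *web* is a finite trivalent graph in $\mathbb R^2$, possibly with circles, with a label $\ell(x)\in P/Q$ on each complementary region $x$. The unbounded region has label 0, and the two sides of an edge have different labels.

A *foam* $G\colon\Gamma_0\to\Gamma_1$ is a compact piecewise smooth 2-complex in $\mathbb R^2\times[0,1]$ whose regions are labeled by the same rules. Near height $i$ it is the product of $\Gamma_i$ with an interval. Locally it is a plane (*facets*), a tripod times a line (*bindings*), or the cone on the 1-skeleton of a tetrahedron (*singular points*). Foams are considered up to isotopy fixing the boundary.

A co-oriented edge or facet thus carries a nonzero difference of labels, that is, a minuscule representation. The regions around a point are pairwise adjacent. Hence singular points occur only in types A and D, and in type $E_7$ there are no bindings.

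**Definition 2.2.** A *coloring* of a web or foam is a map $h$ from regions to $P$ such that $h(x)\in\ell(x)$, $h=0$ on the unbounded region, and the jump of $h$ across every edge or facet is minuscule. We write $h_\beta=(\beta,h)$. The finite set of colorings of $\Gamma$ is denoted by $\mathrm{Col}(\Gamma)$.

Around any point, $h_\beta$ takes one value or two consecutive values. By inspection of the local models, the points where it takes two values form a properly embedded surface $G_\beta=G_{-\beta}$, or a union of circles in the case of a web. The components are the *$\beta$-walls*.

A wall $Z$ has an open bounded side $U_Z$. We say that $Z$ *rises for $\beta$* if $h_\beta$ increases when entering $U_Z$. If the two values of $h_\beta$ along $Z$ are $n$ and $n+1$, we put
$$\beta_Z=(-1)^n\beta,\qquad \omega(Z)=\tfrac12(\text{the even one of } n,\,n+1)\bmod 2 .$$
Neither changes when $\beta$ is replaced by $-\beta$.

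If $Z$ rises for $\alpha$, the *Kempe move* at $Z$ replaces $h$ by $h-\alpha\mathbf 1_{U_Z}$. It applies the reflection $s_\alpha$ to the jumps on $Z$ and fixes the other jumps, so the result is a coloring. The $\alpha$-walls are unchanged, and $Z$ now rises for $-\alpha$.

An orbit under the moves at all $\alpha$-walls is an *$\alpha$-class*. On an $\alpha$-class, the parity of $h_\alpha$ and the component of $h$ orthogonal to $\alpha$ are constant. The functions $\alpha_Z\in\{\pm\alpha\}$ are independent coordinates on it.

### 2.2. The formula

Let $Y=\mathbb R^2$ for a web and $Y=\mathbb R^2\times(0,1]$ for a foam. We write $\chi_c$ for the Euler characteristic with compact supports, and $\int$ for the corresponding Euler integral over $Y$. For a function $k$ on the bounded regions, $k(U)$ is the sum of its values on the regions contained in $U$.

*Type $A_{N-1}$.* Here $P/Q=\mathbb Z/N$, with $\varepsilon_i\mapsto1$. For $p$ in the closure of $x$, let $a_x(p)$ be the least $a\ge1$ such that $\ell(x)+a$ labels a region around $p$. Put $a_x=0$ elsewhere, and $k(x)=\int a_x$. This makes sense for webs and for foams.

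*Types D and E.* Define $m_e$ for edges and $m_f$ for facets as in the introduction. An interval edge of a web is *mixed* if the third regions at its two ends have different labels. Put $o_e=m_e+1$ for a mixed edge, $o_e=m_e$ for any other interval, and $o_e=0$ for a circle.

Regard a facet $f$ as a compact surface. Let $c(f)$ be the number of its singular points and $w(f)$ the number of interval edges of $\Gamma_0\sqcup\Gamma_1$ on it. Put
$$b_f=m_f\chi(f)-\tfrac12\Big(m_fw(f)+c(f)+\sum_{e\subset f\cap\Gamma_1}o_e-\sum_{e\subset f\cap\Gamma_0}o_e\Big),\qquad k(x)=\sum_{f\text{ adjacent to }x}b_f .$$
Along $\partial f$ the label of the third region has at most two possible values. It changes exactly at singular points and across mixed edges. Hence $b_f\in\mathbb Z$.

A *decoration* of a co-oriented facet $f$ is a homogeneous map $D_f$ from its orbit of minuscule weights to $R$, such that $D_f(s_\alpha\mu)\equiv D_f(\mu)\bmod\alpha$ for all roots $\alpha$. For example, a homogeneous polynomial $p$ fixed by the stabilizer of $\mu_0$ gives the *equivariant* decoration $w\mu_0\mapsto w(p)$. We put $D(h)=\prod_fD_f(\mu_f)$, where $\mu_f$ is the jump across $f$.

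**Definition 2.3.** Let $t(v)=\lfloor|v|^2/2\rfloor$. For a wall $Z$ with $|\partial_iZ|$ boundary circles in $\Gamma_i$, let $d(Z)=\frac12(\chi(Z)+|\partial_0Z|-|\partial_1Z|)$. Set
$$\langle G,h\rangle=(-1)^{\sum_xk(x)t(h(x))}\,D(h)\prod_{\beta>0}\ \prod_{Z\ \beta\text{-wall}}\beta_Z^{-d(Z)} .$$
For a closed foam, $\langle F\rangle=\sum_h\langle F,h\rangle$.

The numbers $\int a_x$ and $b_f$ are additive under stacking and vanish for $\Gamma\times[0,1]$. The same is true of the sum of the $d(Z)$ over the $\beta$-walls between two given values $n,n+1$. Thus $\langle G,h\rangle$ is multiplicative under composition and equals 1 on identities. It is also multiplicative when foams are placed side by side.

### 2.3. Behavior under Kempe moves

Fix a root $\alpha$ and an $\alpha$-class of colorings of a web or foam. Let $R_{(\alpha)}\supset\mathbb Q$ be the localization of $R$ at the prime $(\alpha)$.

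A function on the class is *regular* if it is a polynomial in the $\alpha_Z$ over $R_{(\alpha)}$. Equivalently, for all $j\geq0$, its iterated differences along $j$ distinct walls lie in $\alpha^jR_{(\alpha)}$. In particular, a function of a single $\alpha_Z$ is regular if its two values lie in $R_{(\alpha)}$ and agree modulo $\alpha$.

**Lemma 2.4.** *Let $k$ be a rational-valued function on regions with $k(U_Z)\in\mathbb Z$ for every $\alpha$-wall $Z$. On the class,*
$$\Big\lfloor\sum_xk(x)t(h(x))\Big\rfloor\equiv\mathrm{const}+\sum_Zk(U_Z)\,\omega(Z).$$

*Proof.* Up to a constant depending on $x$, we have $t(h(x))=\lfloor h_\alpha(x)^2/4\rfloor$. The latter function vanishes at infinity and jumps only across $\alpha$-walls. If $2j$ is the even value along $Z$, the jump is $\pm j$. So the function is a sum of multiples $\pm j\,\mathbf 1_{U_Z}$. ∎

Let $h^+_\beta(p)$ be the maximum of $h_\beta$ on the regions around $p$, and put
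$$E_\beta=(-1)^{\int\binom{h^+_\beta}{2}}\ \beta^{\int h_\beta^+}.$$
For a web, let $\pi_\beta$ be the product of the $\beta_C$ over the walls $C$ rising for $\beta$. Let $r_\beta$ be the number of these walls minus the number of those rising for $-\beta$. For a foam, $h_0$ and $h_1$ denote the restrictions of $h$ to $\Gamma_0$ and $\Gamma_1$.

**Lemma 2.5.** *For a web, $\int h_\beta^+=r_\beta$ and $E_\beta=\pi_\beta/\pi_{-\beta}$. For a foam,*
$$2\int h^+_\beta=\chi(G_\beta)+r_\beta(h_1)-r_\beta(h_0),\qquad E_\beta=\frac{\pi_\beta(h_1)}{\pi_\beta(h_0)}\prod_{Z\ \beta\text{-wall}}\beta_Z^{d(Z)}.$$

*Proof.* Let $\theta_Z=\mathbf 1_{U_Z\cup Z}$ if $Z$ rises for $\beta$, and $\theta_Z=-\mathbf 1_{U_Z}$ otherwise. If $\psi(0)=0$, then
$$\psi(h_\beta^+)=\sum_Z\big(\psi(n_Z+1)-\psi(n_Z)\big)\theta_Z,$$
where $n_Z$ is the lower value along $Z$. Taking $\psi(n)=n$ and $\psi(n)=\binom n2$ gives $\int h_\beta^+=\sum_Z\int\theta_Z$ and $E_\beta=\prod_Z\beta_Z^{\int\theta_Z}$. For a web, $\int\theta_Z=\pm1$.

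For a foam, $U_Z\cup Z$ is a compact 3-manifold bounded by $Z$ and two planar surfaces $S_0,S_1$. Its Euler characteristic is half that of its boundary. Therefore
$$2\int\theta_Z=\chi(Z)\pm\big(\chi(S_1)-\chi(S_0)\big),$$
with the upper sign if $Z$ rises for $\beta$. With the same sign, $\pm\chi(S_i)=2p_i-|\partial_iZ|$, where $p_i$ counts the circles of $\partial_iZ$ rising for $\beta$. Hence $\int\theta_Z=d(Z)+p_1-p_0$. ∎

An *$\alpha$-pair* is a set of roots $O=\{\beta,\beta+\alpha\}$. Its sum $\gamma_O=2\beta+\alpha$ is orthogonal to $\alpha$. For each point $p$, choose a region $x(p)$ around $p$ maximizing $(\gamma_O,h)$. Make the same choice along each stratum and on the whole class. Put
$$k^O(x)=\chi_c\{p\in Y: x(p)=x\}.$$
The jumps of $h_\beta$ and $h_{\beta+\alpha}$ differ by at most 1, so they never have opposite signs. Thus $x(p)$ maximizes both. For $\beta'\in O$ and $\psi(0)=0$ we get
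$$\int\psi(h^+_{\beta'})=\sum_xk^O(x)\,\psi(h_{\beta'}(x)).\tag{1}$$
In particular, the move at a wall $Z$ rising for $\alpha$ adds $k^O(U_Z)$ to $\int h^+_\beta$ and subtracts it from $\int h^+_{\beta+\alpha}$. So $k^O(U_Z)$ is independent of the choices. For a wall $C$ of a web we write $\delta_O(C)=k^O(U_C)$.

At a vertex on $C$, the *third edge* is the edge not on $C$. Call the vertex *$O$-active* if the jump across its third edge is not orthogonal to $\gamma_O$.

**Lemma 2.6.**
1. *$E_\beta E_{\beta+\alpha}$ is $(-1)^{\sum_Zk^O(U_Z)\omega(Z)}$ times an invertible regular function.*
2. *Let $v_{\rm in}$ and $v_{\rm out}$ count the $O$-active vertices whose third edge is inside and outside $C$ respectively. Both are even, and $\delta_O(C)=1+\frac12(v_{\rm in}-v_{\rm out})$.*

*Proof.* (1) Put $a=h_\beta(x)$ and $b=h_{\beta+\alpha}(x)$. By (1), the product equals
$$\prod_x\Big((-1)^{\binom a2+\binom b2}\beta^a(\beta+\alpha)^b\Big)^{k^O(x)}.$$
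The sum $a+b$ is constant on the class, so $\binom a2+\binom b2=\mathrm{const}+t(h(x))$. Lemma 2.4 gives the sign. Up to a constant, $b$ counts the walls surrounding $x$ which rise for $\alpha$. Since $(\beta+\alpha)/\beta\equiv1\bmod\alpha$, the function $\beta^a(\beta+\alpha)^b$ is a product of invertible regular functions of one variable each.

(2) The function $(\gamma_O,h)$ jumps by $\pm1$ across edges of $C$, and by $0$ or $\pm2$ across third edges. Going once around either side of $C$ shows that $v_{\rm in}$ and $v_{\rm out}$ are even. The active vertices cut $C$ into open arcs on which $x(p)$ is alternately inside and outside. At an active vertex, $x(p)$ is on the side of the third edge. So $\delta_O(C)=1-\frac12(v_{\rm in}+v_{\rm out})+v_{\rm in}$. ∎

An *$\alpha$-half* is an $s_\alpha$-stable set $B$ containing exactly one of $\pm\beta$ for each root $\beta\neq\pm\alpha$. An example is $\Phi^+\setminus\{\alpha\}$, for a positive system in which $\alpha$ is simple. An $\alpha$-half is a disjoint union of $\alpha$-pairs and of roots orthogonal to $\alpha$.

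**Definition 2.7.** Let $C$ be an $\alpha$-wall of a web. We define $\kappa_B(C)\in\mathbb Z/2$ as follows.

In type A, with $\alpha=\varepsilon_i-\varepsilon_j$, the $\alpha$-pairs are $\pm O_l$, where $O_l=\{\varepsilon_i-\varepsilon_l,\varepsilon_j-\varepsilon_l\}$. Put
$$\kappa_B(C)=1+\sum_{l\,:\,-O_l\subset B}\delta_{O_l}(C).$$

In types D and E, let $\mu_e$ be the jump into $U_C$ across $e$. Put
$$\lambda_B(C)=\sum_{O\subset B}\delta_O(C)\gamma_O+\sum_{e\subset C}o_e(\mu_e+s_\alpha\mu_e),\qquad\kappa_B(C)=\tfrac12(\lambda_B(C),y),$$
where $y\in Q$ satisfies $(\alpha,y)=1$.

The vector $\lambda_B(C)$ is orthogonal to $\alpha$. By Lemma A.2, it pairs with every $z\in Q\cap\alpha^\perp$ to a multiple of 4. Taking $z=2y-\alpha$ and $z=y-y'$ shows that $\kappa_B(C)$ is an integer whose parity does not depend on $y$. Both $\lambda_B(C)$ and $\kappa_B(C)$ are constant on the $\alpha$-class.

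**Lemma 2.8.** *For every $\alpha$ there is an $\alpha$-half $B$ such that every $\alpha$-wall $Z$ of a foam satisfies*
$$\sum_{O\subset B}k^O(U_Z)\equiv k(U_Z)+\sum_{C\subset\partial Z}\kappa_B(C).$$

*Proof. Type A.* Take $B$ containing all the $O_l$. Order the regions around a point $p$ cyclically by their labels. The successive jumps are sums of the $\varepsilon_l$ over blocks which partition $\{1,\dots,N\}$. (If $p$ lies inside a region, there is a single block.) Let $x^l(p)$ be the region preceding the block of $l$. Then $a_x(p)=\#\{l:x^l(p)=x\}$.

The region $x^l(p)$ maximizes $h_{\varepsilon_s-\varepsilon_l}$ for every $s\ne l$, so it can be used to compute $k^{O_l}$. The regions $x^i(p)$ and $x^j(p)$ lie on opposite sides of $Z$ if $p\in Z$. Otherwise both lie on the side of $p$. Hence, for webs and foams alike,
$$\sum_{l\ne i,j}k^{O_l}(U_Z)=k(U_Z)-2\chi_c(U_Z\cap Y)-\chi_c(Z\cap Y).\tag{2}$$
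For a foam, $\chi_c(Z\cap Y)=\chi(Z)\equiv|\partial Z|$. Since $\kappa_B=1$, the claim follows.

*Types D and E.* Take any $B$. Regard weights as linear forms, and consider the quadratic forms
$$I(h)=\sum_{\beta\in B}\Big(\int h_\beta^+\Big)\beta^2,\qquad A(h_i)=\sum_{\beta\in B}r_\beta(h_i)\beta^2+\sum_{e\subset\Gamma_i}o_e\mu_e^2 .$$
By Lemmas 2.5 and A.1, on the $\alpha$-class we have
$$2I(h)=\mathrm{const}+2\sum_fb_f\mu_f^2+A(h_1)-A(h_0).$$
We may assume that $Z$ rises for $\alpha$. Perform the move at $Z$. It changes $I$ by $-\alpha\sum_Ok^O(U_Z)\gamma_O$. For $f\subset Z$ with inward jump $\mu_f$, it changes $\mu_f^2$ by $-\alpha(2\mu_f-\alpha)$. On the boundary it is the product of the moves at the circles $C\subset\partial Z$, and each of these changes $A$ by $\pm\alpha\lambda_B(C)$. Evaluating at $y$ and dividing by $-2$ gives
$$\sum_Ok^O(U_Z)(\gamma_O,y)=\sum_{f\subset Z}b_f\,(2\mu_f-\alpha,y)+\sum_{C\subset\partial Z}\pm\tfrac12(\lambda_B(C),y).$$
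The numbers $(\gamma_O,y)$ and $(2\mu_f-\alpha,y)$ are odd, and $k(U_Z)\equiv\sum_{f\subset Z}b_f$. ∎

For a web and an $\alpha$-half $B$, put
$$u_B=(-1)^{\sum_C\kappa_B(C)\omega(C)}\prod_{\beta\in B}\pi_\beta ,$$
where $C$ runs over the $\alpha$-walls. The values of $u_B$ are units of $R_{(\alpha)}$.

**Proposition 2.9.** *Let $B$ be as in Lemma 2.8. On each $\alpha$-class of a decorated foam $G$,*
$$\langle G,h\rangle\,\frac{u_B(h_0)}{u_B(h_1)}=(\text{a regular function})\cdot\prod_{Z\ \alpha\text{-wall}}\alpha_Z^{\,g(Z)+|\partial_1Z|-1},$$
*where $g(Z)$ is the genus of $Z$.*

*Proof.* We have $-d(Z)=g(Z)+|\partial_1Z|-1$, and $D(h)$ is regular. By Lemma 2.5, the other walls and the factors $\pi_\beta$ together contribute $\prod_{\beta\in B}E_\beta^{-1}$. For $\beta\perp\alpha$, the function $E_\beta$ is a constant unit. Apply Lemma 2.6(1) to the pairs, and Lemma 2.4 to the sign in Definition 2.3. Since $\omega(C)=\omega(Z)$ for $C\subset\partial Z$, the signs cancel by Lemma 2.8. ∎

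**Corollary 2.10.** *For a closed foam, $\langle F\rangle\in R$. If the decorations are equivariant, then $\langle F\rangle\in R^W$.*

*Proof.* For $j\ge-1$, the sum $\alpha^j+(-\alpha)^j$ is a polynomial. By Proposition 2.9, the sum over each $\alpha$-class therefore lies in $R_{(\alpha)}$. Only roots can occur in the denominator of $\langle F\rangle$, so $\langle F\rangle\in R$. For equivariant decorations, $\langle F,wh\rangle=w\langle F,h\rangle$. ∎

## 3. Categorification of the web evaluation

### 3.1. The state sum

For a web $\Gamma$, put
$$\langle\Gamma\rangle_q=\sum_{h\in\mathrm{Col}(\Gamma)}q^{r(h)},\qquad r(h)=\sum_{\beta>0}r_\beta(h).$$
Since $W$ acts on colorings, this does not depend on the positive system. In type A it is the MOY evaluation [Ro, Theorem 2.6]. In type D it is the state sum of [BRW], whose bicolored cycles are the walls of the roots $\varepsilon_b\pm\varepsilon_a$. In general it has the following meaning.

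**Proposition 3.1.** *Let $v=-q^{-1}$. The $U_v(\mathfrak g)$-intertwiners attached to cups, caps and vertices, each of which is unique up to a scalar, can be normalized so that every web $\Gamma$ evaluates to $\langle\Gamma\rangle_q$.*

*Proof.* A minuscule module has a weight basis $(x_\mu)$ in which all nonzero matrix entries of the $E_i$ and $F_i$ are 1. Consider a web in a horizontal strip, with vertical ends. Reading the jumps from left to right, a coloring determines a basis vector of a tensor product at each end. Orient each $\beta$-wall with the larger value of $h_\beta$ on its left. Weight the coloring by $q$ to the total rotation number of the walls of all positive roots. The resulting matrices respect composition and juxtaposition, and give $\langle\Gamma\rangle_q$ on closed webs.

Let $\alpha$ be simple. Rotation numbers are sums of contributions of edges and vertices. At each of these, a Kempe move along an $\alpha$-circle or $\alpha$-arc acts on the jumps trivially or by $s_\alpha$. As $s_\alpha$ permutes the other positive roots, their total contribution is constant on each $\alpha$-class.

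Each class therefore contributes a scalar multiple of a Temperley–Lieb diagram. This diagram acts on two-dimensional $U_v(\mathfrak{sl}_2)$-submodules, and the remaining tensor factors are trivial modules. Its cup and cap have coefficient $q^{\pm1/2}$ on $x_\pm\otimes x_\mp$. When $v=-q^{-1}$, they are intertwiners for $\Delta E=E\otimes1+K\otimes E$ and $\Delta F=F\otimes K^{-1}+1\otimes F$. ∎

### 3.2. State spaces

**Definition 3.2.** The *state space* $M(\Gamma)$ is the $R$-module of functions $\varphi\colon\mathrm{Col}(\Gamma)\to R$ which satisfy, for every root $\alpha$,
$$\varphi/u_B\ \text{ is regular on every $\alpha$-class.}\tag{$C_\alpha$}$$

The choice of the $\alpha$-half $B$ does not matter. Replacing a root orthogonal to $\alpha$ by its negative multiplies $u_B$ by a unit which is constant on the class. Replacing a pair $O$ by $-O$ changes $\kappa_B(C)$ by $\delta_O(C)$. By Lemmas 2.5 and 2.6, it therefore multiplies $u_B$ by an invertible regular function.

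Let $N(h)$ be the total number of walls of all positive roots. We give $\varphi$ degree $j$ if every $\varphi(h)$ is homogeneous of degree $j+N(h)$. The function $N-\deg u_B$ is constant on each $\alpha$-class, because $\sum_{\beta\in B}r_\beta$ is. The criterion by iterated differences then shows that $M(\Gamma)$ is graded.

For a decorated foam $G\colon\Gamma_0\to\Gamma_1$, define
$$(M(G)\varphi)(h')=\sum_{h\,:\,h_1=h'}\langle G,h\rangle\,\varphi(h_0).$$

**Proposition 3.3.** *$M$ is a functor, and $M(G)$ has degree $\deg D-\sum_{\beta>0}\chi(G_\beta)$.*

*Proof.* Compatibility with composition was noted after Definition 2.3. Let $\varphi\in M(\Gamma_0)$, and fix $\alpha$. By Proposition 2.9, $M(G)\varphi/u_B$ is an $R_{(\alpha)}$-linear combination of push-forwards, from $\alpha$-classes of $G$, of monomials
$$\prod_Z\alpha_Z^{\,n_Z+|\partial_1Z|-1},\qquad n_Z\ge0.$$
Such a push-forward is a product over the walls. A wall with $\partial_1Z=\emptyset$ contributes the polynomial $\alpha^{n_Z-1}+(-\alpha)^{n_Z-1}$. A wall with top circles $C_1,\dots,C_s$ contributes the regular function
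$$\alpha_{C_1}^{n_Z}\prod_{j=2}^s\tfrac12(\alpha_{C_1}+\alpha_{C_j}).$$
So $(C_\alpha)$ holds. In particular, the values of $M(G)\varphi$ lie in every $R_{(\alpha)}$, hence in $R$.

The degree is read off from Definition 2.3. It does not depend on the coloring. In type A this follows from the blocks in the proof of Lemma 2.8, whose sizes depend only on labels. In types D and E it follows by taking traces in Lemma A.1. ∎

Fix a positive system and put $\pi=\prod_{\beta>0}\pi_\beta$. A total order on $\mathrm{Col}(\Gamma)$ is *admissible* if the move at a wall rising for a positive root always gives a smaller coloring. Such orders exist: sort by $\sum_x(\rho,h(x))$, where $\rho$ is the half-sum of the positive roots. Fix one. Let $M_{\ge h}$ and $M_{>h}$ be the submodules of functions supported on the colorings $\ge h$ and $>h$.

Let $\varphi\in M_{\geq h}$, and suppose that $p$ walls of $h$ rise for $\alpha>0$. The iterated difference of $\varphi/u_B$ along these walls is $\pm\varphi(h)/u_B(h)$. So $\alpha^p$ divides $\varphi(h)$. Consequently, $\varphi\mapsto\varphi(h)/\pi(h)$ gives an exact sequence
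$$0\to M_{>h}\to M_{\ge h}\to I_h\to0,\tag{3}$$
where $I_h\subset R$ is a homogeneous ideal. The surjection lowers degrees by $\deg\pi(h)-N(h)=r(h)$. We shall prove that $I_h=R$.

### 3.3. Subsystems of rank at most two

**Proposition 3.4.** *If $\Phi=A_2$, every $I_h$ contains a nonzero integer.*

*Proof.* Write $H$ for Hilbert series after tensoring with $\mathbb Q$. By (3), $H(M(\Gamma))\le\langle\Gamma\rangle_qH(R)$ coefficientwise. Equality is equivalent to the claim. We prove the reverse inequality by induction on the number of vertices, and then on the number of circles. The empty web is clear.

Webs of type $A_2$ are bipartite. By Euler's formula, an innermost component is a circle or has a bounded digon or square face. By [MOY, Ro], a circle contributes a factor $q^2+1+q^{-2}$ to $\langle\Gamma\rangle_q$, a digon contributes $q+q^{-1}$, and a square is the sum of its two smoothings $\Gamma^1,\Gamma^2$. It suffices to realize each rule by an injective graded map into $M(\Gamma)$.

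For a circle, use the cup decorated by $1$, $3\mu$ and $(3\mu)^2$; note that $3\mu\in Q$. These maps have degrees $-2,0,2$. For a digon, use the foam creating it, with one new facet decorated by $1$ or $3\mu$. The degrees are $-1,1$. In both cases the direct sum of the maps is injective, by Vandermonde's determinant.

For a square, let $G^i\colon\Gamma^i\to\Gamma$ create a digon on each of the two arcs and join the digons by a saddle. The matrix of $M(G^1)\oplus M(G^2)$ has one block for each coloring of the regions other than the square. The values on the four neighboring regions form a closed walk in a hexagon, so two opposite ones agree. If only one opposite pair agrees, the block is a nonzero $1\times1$ matrix.

If both pairs agree, the block is $2\times2$. The boundary of the square is then an $\alpha$-wall, and the two colorings of $\Gamma$ differ by the move at it. This wall bounds a disk in $G^i_\alpha$. Of the two other positive roots $\beta,\beta'$, exactly one has a surface passing through the saddle. In particular, $G^i$ has degree 0. Changing either $i$ or the coloring exchanges the roles of $\beta$ and $\beta'$. The ratio of the two terms of the determinant is therefore $\pm(\beta/\beta')^{\pm1}$, so the determinant is nonzero. ∎

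**Proposition 3.5.** *For any $\Phi$, no $I_h$ is contained in a prime $\mathfrak p\subset R$ of height at most 2.*

*Proof.* At most three independent roots span a parabolic subsystem with components of type A. They form a basis of its root lattice, which is a direct summand of $Q$. Hence $\Psi=\Phi\cap\mathfrak p$ is parabolic of type $\emptyset$, $A_1$, $A_1\times A_1$ or $A_2$. In the last case $\mathfrak p$ is generated by $\Psi$, so it contains no nonzero integer.

It suffices to find an $R$-valued function $\varphi$, supported on colorings $\ge h$, which satisfies $(C_\alpha)$ for $\alpha\in\Psi$ and has $\varphi(h)/\pi(h)\in R_{\mathfrak p}^\times$. Indeed, after multiplication by a high power of $\prod_{\beta\notin\Psi}\beta$ it satisfies the other conditions too.

Let $\mathcal C$ be the set of colorings with the same component orthogonal to $\Psi$ as $h$. It is a union of $\alpha$-classes for each $\alpha\in\Psi$, and we take $\varphi=0$ outside $\mathcal C$. Let $B_0$ be the set of roots that are positive on a generic vector of $\Psi^\perp$. It is stable under $W_\Psi$. Put $\pi_0=\prod_{\beta\in B_0}\pi_\beta$.

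*First case: the positive roots of $\Psi$ are pairwise orthogonal.* Then $\mathcal C$ is the orbit of $h$ under the commuting moves at the walls of $\Psi$. For $\alpha\in\Psi^+$ use the half $B(\alpha)=B_0\cup(\Psi^+\setminus\{\alpha\})$. Define
$$\varphi=\pi_0\prod_{\alpha\in\Psi^+}\Big((-1)^{\sum_C\kappa_{B(\alpha)}(C)\omega(C)}\prod_{C\text{ rising for }\alpha\text{ in }h}\tfrac12\big(\alpha_C+\alpha_C(h)\big)\Big).$$
This has the required support and the required value at $h$. It satisfies the conditions provided that $\kappa_{B(\alpha)}(C)$ is invariant under the moves for the other root $\alpha'\in\Psi^+$, when there is one.

By Lemma 2.6(2), those moves preserve $\delta_O+\delta_{s_{\alpha'}O}$. This settles type A. Types D and E are settled by Lemma A.3.

*Second case: $\Psi=\{\varepsilon_i-\varepsilon_j\}$ has type $A_2$.* Denote by a bar the orthogonal projection to its span. Erase the edges whose jump projects to zero, and label the regions by the classes of $\bar h$. This gives an $A_2$-web $\bar\Gamma$ which depends only on $\mathcal C$.

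Projection is a bijection $\mathcal C\to\mathrm{Col}(\bar\Gamma)$. Indeed, changing the projection of a jump within its orbit amounts to applying an element of $W_\Psi$ to the jump. The bijection respects the walls and moves of $\Psi$, so $\mathrm{Col}(\bar\Gamma)$ inherits an admissible order.

For $\alpha=\varepsilon_i-\varepsilon_j$, let $l$ be the third index and use $B=B_0\cup O_l$. We claim that a single rational-valued function $k'$ on the regions of $\Gamma$ satisfies
$$k'(U_C)\in\mathbb Z\quad\text{and}\quad\kappa_B(C)\equiv1+k'(U_C)\tag{4}$$
for all colorings in $\mathcal C$, all $\alpha\in\Psi$ and all $\alpha$-walls $C$.

In type A, choose the generic vector with its largest coordinates at the three indices of $\Psi$. Then $k'=0$ works.

In types D and E, compute $\kappa_B(C)$ with $y=\varepsilon_i-\varepsilon_l$. There are three contributions to $(\lambda_B(C),y)$.

- Each pair $O\subset B_0$ lies in a three-element $W_\Psi$-orbit $\Theta$, and each such orbit contains one $\alpha$-pair. The orbit projects to $\eta_\Theta\{\varepsilon_1,\varepsilon_2,\varepsilon_3\}$ for a sign $\eta_\Theta$, and $(\gamma_O,y)=\eta_\Theta$. A region maximizing $\sum_{\beta\in\Theta}h_\beta$ around a point maximizes each summand, and this sum is constant on $\mathcal C$. So one function $k^\Theta$ serves as $k^O$ for all $\alpha\in\Psi$ and on all of $\mathcal C$. The contribution is $\sum_\Theta\eta_\Theta k^\Theta(U_C)$.
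- For $e\subset C$, the number $(\mu_e+s_\alpha\mu_e,y)=\pm1$ represents the inward difference of the labels of $\bar\Gamma$ in $\mathbb Z/3$. For any co-oriented edge, let $\eta_e\in\{0,\pm1\}$ represent this difference. Let $k''(x)$ be the sum of the $o_e\eta_e$ over the edges of $x$, co-oriented into $x$. Interior edges cancel, so the contribution is $k''(U_C)$.
- The pair $O_l$ contributes $3\delta_{O_l}(C)=3\bar k(U_C)-6$, by (2) applied to $\bar\Gamma$. Here $\bar k$ is the type A function of $\bar\Gamma$, with each value placed on one of the corresponding regions of $\Gamma$.

Thus $k'=\frac12\big(\sum_\Theta\eta_\Theta k^\Theta+k''+3\bar k\big)$ satisfies (4).

By Proposition 3.4, there is $\bar\varphi\in M(\bar\Gamma)_{\ge\bar h}$ whose image in $I_{\bar h}$ is a nonzero integer. For $h'\in\mathcal C$ put
$$\varphi(h')=(-1)^{\lfloor\sum_xk'(x)t(h'(x))\rfloor}\,\pi_0(h')\,\bar\varphi(\bar h').$$
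On $\bar\Gamma$ we have $\kappa_{O_l}=1$. By (4) and Lemma 2.4, $\varphi/u_B=\pm\bar\varphi/u_{O_l}$ with a constant sign on each $\alpha$-class. So $\varphi$ has the required properties. ∎

### 3.4. The main theorem

**Theorem 3.6.** *For every web $\Gamma$, the graded $R$-module $M(\Gamma)$ is free of graded rank $\langle\Gamma\rangle_q$. The functor $M$ is monoidal, $M(\emptyset)=R$, and a closed foam $F$ acts by $\langle F\rangle$.*

*Proof.* Suppose that some $I_h$ is proper, and let $\mathfrak p$ be a minimal prime over $\prod_hI_h$. By Proposition 3.5 its height is at least 3.

The module $M_{\ge h}$ is cut out of a finite free module by conditions defined over the rings $R_{(\alpha)}$. So it is the intersection of its localizations at primes of height one, that is, it is reflexive.

Localize everything at $\mathfrak p$, and take the largest $h$ for which $I_h$ is still proper. Then $R/I_h$ has finite length, and $M_{>h}$ is free by (3). The sequence (3) gives an exact sequence of local cohomology
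$$H^1_{\mathfrak p}(M_{\ge h})\to H^1_{\mathfrak p}(I_h)\to H^2_{\mathfrak p}(M_{>h}).$$
The first term vanishes because $M_{\ge h}$ is reflexive, hence of depth at least 2. The last vanishes because $R_{\mathfrak p}$ is regular of dimension at least 3. But $H^1_{\mathfrak p}(I_h)\cong R/I_h\neq0$, a contradiction.

Hence all $I_h=R$. By (3), $M(\Gamma)$ has a basis of elements $\varphi_h\in M_{\ge h}$ of degree $r(h)$ with $\varphi_h(h)=\pi(h)$, and any such family is a basis.

For two webs side by side, the products of their basis elements form such a family for the lexicographic order, which is admissible. So $M$ is monoidal. The last two assertions hold by definition. ∎

Together with Corollary 2.10 and Proposition 3.1, this proves the theorem of the introduction.

## 4. Applications and questions

### 4.1. Comparison with the formula of Robert and Wagner

In [RW], a coloring $c$ assigns subsets of $\{1,\dots,N\}$ to the facets. It determines monochrome surfaces $F_i$, bichrome surfaces $F_{ij}$, and numbers $\theta^\pm_{ij}$ of positive and negative circles in $F_i\cap F_j\cap F_{ij}$. Apart from decorations, its contribution is
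$$(-1)^{\sum_ii\chi(F_i)/2+\sum_{i<j}\theta^+_{ij}}\prod_{i<j}(X_i-X_j)^{-\chi(F_{ij})/2}.$$
Suppose that $F$ is embedded in $\mathbb R^3$. Then $c$ defines a function $H$ from regions to $\mathbb Z^N$, zero at infinity, which jumps by $\sum_{i\in c(f)}\varepsilon_i$ across the oriented facet $f$. Erasing the facets labeled $0$ or $N$ gives a foam in our sense, colored by $h=H\bmod(1,\dots,1)$. This is a bijection on colorings. Identify $\varepsilon_i-\varepsilon_j$ with $X_i-X_j$.

**Proposition 4.1.** *The two contributions agree up to a sign which is independent of the coloring.*

*Proof.* Since $F_{\varepsilon_i-\varepsilon_j}=F_{ij}$, only the signs need to be compared. We work modulo 2 and discard terms independent of the coloring, such as those depending only on $\sum_iH_i$.

Around a point, the values of $H$ form a chain starting at a least element $H^-$. This orders linearly the blocks from the proof of Lemma 2.8. Write $[i\prec j]=1$ if the block of $i$ precedes that of $j$, and $0$ otherwise. Then
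$$h^+_{\varepsilon_i-\varepsilon_j}=H^-_i-H^-_j+[i\prec j],\qquad H(x^j)=H^-+\sum_i[i\prec j]\,\varepsilon_i .$$
By Lemma 2.5, our sign exponent is
$$\int\Big(\sum_{i<j}\binom{h^+_{\varepsilon_i-\varepsilon_j}}2+\sum_jt(h(x^j))\Big).$$
The quadratic terms add up to $N\sum_i(H_i^-)^2\equiv N\sum_iH^-_i$, which we discard. What remains is
$$\sum_ii\int H_i^-+\sum_{i<j}\int_{F_{ij}}H_j^- .$$

As in Lemma 2.5, $\int H_i^-=-\chi(F_i)/2$. On the closed orientable surface $F_{ij}$, the function $H_j^-$ jumps by 1 across the circles of $F_i\cap F_j\cap F_{ij}$ on which $j\prec i$, and nowhere else. Its integral has the parity of the number of these circles. That number is $\theta^+_{ij}$ or $\theta^-_{ij}$, according to the co-orientation convention. The convention is immaterial, because $\sum_{i<j}(\theta^+_{ij}+\theta^-_{ij})\equiv\sum_{i<j}\chi(F_i\cap F_j)$ does not depend on the coloring. ∎

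### 4.2. Minuscule flag varieties

Let $\Gamma$ be a circle, so that $\mathrm{Col}(\Gamma)$ is an orbit of minuscule weights. Here $\omega=0$, and $u_B(s_\alpha\mu)=s_\alpha u_B(\mu)$. Thus $u_B$ is an invertible regular function, and
$$M(\Gamma)=\{\varphi:\ \varphi(s_\alpha\mu)\equiv\varphi(\mu)\bmod\alpha\ \text{ for all }\alpha,\mu\}.$$
Over $\mathbb Q$, and up to a degree shift, this is the GKM presentation of the torus-equivariant cohomology of the corresponding flag variety [GKM, GHZ]. Besides Grassmannians, we obtain even-dimensional quadrics, spinor varieties, the Cayley plane and the Freudenthal variety.

### 4.3. The universal construction in type $E_6$

The universal construction attaches to $\Gamma$ the span of the foams $\emptyset\to\Gamma$, modulo the kernel of the evaluation pairing. It is a quotient of the submodule of $M(\Gamma)$ spanned by the elements $M(G)(1)$.

**Proposition 4.2.** *Let $\Gamma$ be the 1-skeleton of a cube, viewed as an $E_6$-web. The universal construction gives a module of rank less than $\langle\Gamma\rangle_{q=1}$.*

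*Proof.* Use the coordinates from the proof of Lemma A.2. Put the values $\pm\alpha/2$, then $\varepsilon_1,\varepsilon_2$, then $-\varepsilon_3,-\varepsilon_4$ on the three pairs of opposite faces, with $\alpha/2$ on the unbounded face. Subtracting $\alpha/2$ everywhere gives a coloring $h$. The eight vertices see eight distinct triples of values.

A foam $\emptyset\to\Gamma$ has no singular points, so a binding starting at one vertex ends at another. In a coloring of the foam, these two vertices see the same triple. So $h$ never extends, and every $M(G)(1)$ vanishes at $h$. ∎

### 4.4. Further questions

We do not know whether foams span $M(\Gamma)$ in type D. It would be interesting to extend $M$ to the 4-valent vertices of [BRW], and from there to links. The conjecture of [BER] also involves non-minuscule fundamental representations, for which our walls are not defined.

## Appendix A. Three computations in types D and E

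**Lemma A.1.** *For every foam $G$ there is a constant $c$, independent of the coloring, such that, as quadratic forms,*
$$\sum_{\beta>0}\chi(G_\beta)\beta^2=c\,|\cdot|^2+\sum_f\big(2m_f\chi(f)-m_fw(f)-c(f)\big)\mu_f^2 .$$

*Proof.* For a facet, binding or singular point $\sigma$, let $q_\sigma$ be the sum of the $\beta^2$ over the positive roots with $\sigma\subset G_\beta$.

For a facet with jump $\mu$, the stabilizer of $\mu$ acts irreducibly on $\mu^\perp$. So $q_f=a|\cdot|^2+2m\mu^2$ for some $a,m$. Let $s$ be the number of roots with $(\beta,\mu)=1$. Evaluating at $\mu$ and taking the trace give
$$s=a|\mu|^2+2m|\mu|^4,\qquad 2s=a\operatorname{rk}\Phi+2m|\mu|^2 .$$
The solutions are as follows, so that $m=m_f$.

| | vector | half-spin | $E_6$ | $E_7$ |
|---|---|---|---|---|
| $s$ | $2n-2$ | $n(n-1)/2$ | 16 | 27 |
| $(\mu,\mu)$ | 1 | $n/4$ | $4/3$ | $3/2$ |
| $a$ | 2 | $n-2$ | 4 | 6 |
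| $m$ | $n-2$ | 2 | 3 | 4 |

A surface $G_\beta$ containing a binding contains two of its three facets. So the form of a binding is half the sum of the forms of its facets.

At a singular point we are in type D. After a translation and a signed permutation of coordinates, the four values are $0$, $\varepsilon_1$ and $(\frac12,\dots,\frac12,\pm\frac12)$. The roots constant on them are the $\varepsilon_i-\varepsilon_j$ with $1<i,j<n$. Put $\zeta=\varepsilon_2+\dots+\varepsilon_{n-1}$. Then
$$q_\sigma=n|\cdot|^2+(n-2)(\varepsilon_1^2+\varepsilon_n^2)+\zeta^2=n|\cdot|^2+\sum_{f\ni\sigma}(m_f-1)\mu_f^2,$$
since the six jumps are, up to sign, $\varepsilon_1$, $\varepsilon_n$ and $\frac12(\zeta\pm\varepsilon_1\pm\varepsilon_n)$.

Finally, $\chi(G_\beta)$ is the sum of the $\chi(f)$ over its facets, minus the number of its interval bindings, plus the number of its singular points. A facet has $c(f)+w(f)$ interval bindings. Collecting the coefficient of $\mu_f^2$ gives the formula. ∎

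**Lemma A.2.** *For an $\alpha$-wall $C$ of a web and $z\in Q\cap\alpha^\perp$, we have $(\lambda_B(C),z)\in4\mathbb Z$.*

*Proof.* Put $z_O=\frac12(\gamma_O,z)\in\mathbb Z$. For a vertex $p$ on $C$, let $S(p)$ be the sum of the $z_O^2$ over the pairs $O\subset B$ for which $p$ is active. By Lemma 2.6(2),
$$\tfrac12(\lambda_B(C),z)\equiv\sum_{O\subset B}z_O^2+\tfrac12\sum_pS(p)+\sum_{e\subset C}o_e(\mu_e,z).$$
Apply the identity $\sum_{\beta>0}\beta^2=(\text{Coxeter number})\,|\cdot|^2$ to $\Phi$ and to $\Phi\cap\alpha^\perp$. It shows that the first sum is $3|z|^2$ in type $E_6$ and $4|z|^2$ in type $E_7$. Both are even. This finishes type $E_7$, where there are no vertices. From now on we orient the jumps on $C$ so that $(\alpha,\mu_e)=1$.

*Type $E_6$.* Here $\Phi\cap\alpha^\perp=A_5$, with weights $\varepsilon_1,\dots,\varepsilon_6$ of sum zero. Put $z_i=(\varepsilon_i,z)$. The roots pairing to 1 with $\alpha$ are the $\alpha/2+\varepsilon_i+\varepsilon_j+\varepsilon_l$ with distinct indices. The jumps on $C$ are alternately of the forms $\alpha/2+\varepsilon_i$ and $\alpha/2-\varepsilon_j$, with $i\neq j$ at each vertex. At such a vertex,
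$$S(p)=\sum_{l\ne i,j}(z_i+z_j+z_l)^2=|z|^2+z_i^2+z_j^2+4z_iz_j .$$
The number of vertices and $|z|^2$ are both even. So $\frac12\sum_pS(p)\equiv\sum_e(\mu_e,z)$, summed over the interval edges. These edges have $o_e=3$, which proves the claim.

*Type D.* Take $\alpha=\varepsilon_1-\varepsilon_2$. Then $z_1=z_2$, and $\sum_{j\ge3}z_j$ is even. Up to sign, the $z_O$ are the numbers $z_1\pm z_j$ with $j\ge3$, so the first sum is even. We may assume that $C$ has vertices. They are of two kinds.

- *First kind.* The third edge has jump $\nu=\pm\varepsilon_j$. Then $\frac12S(p)=z_1^2+z_j^2\equiv z_1+(\nu,z)$.
- *Second kind.* The vertex is an end of a vector edge of $C$, and the third edge has jump $\pm\frac12(1,1,s_3,\dots,s_n)$. Then $S(p)=\sum_{j\ge3}(z_1+s_jz_j)^2\equiv nz_1^2+|z|^2\bmod4$.

A vector edge of $C$ has $(\mu_e,z)=\pm z_1$. Its two ends contribute $nz_1$, which cancels $m_e(\mu_e,z)$. Half-spin edges have $m_e=2$. It remains to prove
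$$\sum_{\text{first kind}}\big(z_1+(\nu,z)\big)\equiv\sum_{e\text{ mixed}}(\mu_e,z).\tag{5}$$

Put $\sigma(e)=1$ if the jumps on the two neighbors of $e$ along $C$ lie in different classes of $P/Q$, and $\sigma(e)=0$ otherwise. For a half-spin edge, $\sigma(e)$ is the parity of the number of its ends of the first kind. Along $C$, the half-spin class changes exactly at vertices of the first kind and across vector edges with $\sigma(e)=1$. So the number of these vertices and the number of these edges have the same parity. Hence the left side of (5) is congruent to $\sum_e\sigma(e)(\mu_e,z)$.

Put $\xi(e)=1$ if the third edges at the ends of $e$ lie on opposite sides of $C$, and $\xi(e)=0$ otherwise. Translate the labels so that the sides of $e$ with lower and higher $h_\alpha$ have labels $0$ and $a$. If the third region at an end has label $b$, the next jump has class $b$ or $a-b$, according to the side of that region. The map $b\mapsto a-b$ exchanges the two possible values of $b$, unless $n$ is odd and $e$ is a vector edge, in which case it fixes them. Therefore
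$$[e\text{ mixed}]+\sigma(e)\equiv\begin{cases}0&\text{if $n$ is odd and $e$ is a vector edge,}\\ \xi(e)&\text{otherwise.}\end{cases}\tag{6}$$

The jumps $\nu$ across the third edges inside $C$, taken in order along $C$, sum to zero. It follows that
$$\sum_e\xi(e)(\mu_e,z)\equiv\sum_{\text{inside}}(\nu,z)=0 .$$
It also follows that an even number of these $\nu$ are half-spin weights. That is, $\sum\xi(e)$ over the vector edges of $C$ is even. Together with (6), these two facts give (5). ∎

**Lemma A.3.** *Let $\alpha'$ be a root orthogonal to $\alpha$, and suppose that $s_{\alpha'}$ permutes the pairs of the $\alpha$-half $B$. Then the move at an $\alpha'$-wall $C'$ preserves $\kappa_B(C)$.*

*Proof.* The move preserves $\delta_O+\delta_{s_{\alpha'}O}$. If $s_{\alpha'}O\ne O$, then $\gamma_O-\gamma_{s_{\alpha'}O}=\pm2\alpha'$. So $\lambda_B(C)$ changes by $2j\alpha'$ for an integer $j$ with
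$$j\equiv\sum_O\Delta\delta_O+\sum_{e\subset C\cap C'}o_e .$$
Here $\Delta$ denotes the change under the move, and $O$ runs over representatives of the two-element orbits of $s_{\alpha'}$. It suffices to show that $j$ is even.

If some root $z\perp\alpha$ has $(\alpha',z)=1$, this follows from Lemma A.2. Otherwise $\alpha'$ spans an $A_1$ component of $\Phi\cap\alpha^\perp$. Then $\Phi=D_n$, and up to an automorphism of $\Phi$ we have $\alpha=\varepsilon_1-\varepsilon_2$ and $\alpha'=\varepsilon_1+\varepsilon_2$. (For $n=4$ all $m_e$ equal 2, so triality preserves our definitions.)

The edges common to $C$ and $C'$ are now vector edges, and only their ends affect the $\delta_O$. A common circle contributes nothing. Let $e$ be a common interval, and let $\pm\frac12(1,1,s_3,\dots,s_n)$ and $\pm\frac12(1,1,s'_3,\dots,s'_n)$ be the jumps on the third edges at its ends.

As representatives, take the pairs with $\gamma_O=\pm(\varepsilon_1+\varepsilon_2+2\varepsilon_i)$, $i\ge3$. For such a pair, the move changes the number of active ends of $e$ by $-(s_i+s_i')$. So $e$ contributes
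$$\#\{i\ge3:s_i=s_i'\}+o_e\equiv\sigma(e)+[e\text{ mixed}]$$
to $j$. By (6), $j$ is even if $n$ is odd. If $n$ is even, then $j\equiv\sum_{e\subset C\cap C'}\xi(e)$. This is the number of times $C'$ crosses $C$, which is even. ∎
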